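# Stable self-similar blow-up for the Hartree equation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every sufficiently large dimension, the focusing Hartree equation has a smooth self-similar blow-up solution which is asymptotically stable without symmetry assumptions. This gives, in those dimensions, the stable blow-up regime conjectured by Yang, Roudenko and Zhao. The profile is selected from an explicit curve of solutions of a limit problem governed by Liouville's equation.

## 1. Introduction

The rigorous results on self-similar blow-up for mass-supercritical Schrödinger equations concern local nonlinearities, and they fall into three groups:

- Results for powers close to the mass-critical one. Stable blow-up at the self-similar rate was obtained in [MRS], exact profiles in [BMR], and their asymptotic stability in [Li].
- Computer-assisted constructions of profiles for the cubic equation in $\mathbb R^3$ and nearby powers [DS], [DF], [DL].
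- Results for defocusing, energy-supercritical equations [MRRS], [BCGS], [O].

We consider the focusing Hartree, or Schrödinger–Newton, equation
$$i\psi_t+\Delta\psi+\big((-\Delta)^{-1}|\psi|^2\big)\psi=0,\qquad x\in\mathbb R^d,\tag{1}$$
which is mass-supercritical for $d\ge5$. The following is known about its singularities.

1. For $d\ge4$, the virial argument [Gl] shows that data of negative energy and finite variance blow up. It does not describe the singularity.
2. In the critical dimension $d=4$, mass concentration and solutions of pseudo-conformal type have been studied in detail [MXZ], [KLR], [GSW].
3. For the supercritical Hartree equation and its generalizations, Yang, Roudenko and Zhao [YRZ, Conjecture 2] conjectured that stable blow-up is self-similar, with the square-root law and a profile of decreasing modulus which does not oscillate at infinity. They found such profiles numerically for generalized equations in dimensions 3 and 4. To our knowledge, no such profile has been proved to exist for (1) in any dimension.

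Let $X$ be the Banach space with norm
$$\|u\|_X=\|\hat u\|_{L^{p}}+\||\xi|^4\hat u\|_{L^1},\qquad p=\tfrac{4d}{4d-7}.$$
It contains $H^k(\mathbb R^d)$ densely for $k>d/2+4$. Our result is the following.

**Theorem 1.** *There is $d_0$ such that the following holds for every $d\ge d_0$.*

*(i) There are $\omega\in\mathbb R$ and a smooth radial $Q\in X$ with*
$$\Delta Q+i(2+i\omega+y\cdot\nabla)Q+\big((-\Delta)^{-1}|Q|^2\big)Q=0.\tag{2}$$
*The modulus $|Q|$ is strictly decreasing, and $|y|^{2+i\omega}Q(y)$ has a nonzero limit at infinity. As $d\to\infty$, $\omega\to2$ and $Q-2\sqrt2\,(1+|y|^2/d)^{-1-i}\to0$ uniformly.*

*(ii) If $\delta=\|\psi_0-Q\|_X$ is small enough, there are $T,\theta,x_0$ with $|T-\frac12|+|\theta|+|x_0|\le C_d\delta$ such that the solution of (1) with datum $\psi_0$ satisfies, for $0\le t<T$ and $\varrho=\sqrt{2(T-t)}$,*
$$\psi(t,x)=e^{i\theta}\varrho^{-2-i\omega}\,(Q+v(t))\Big(\frac{x-x_0}{\varrho}\Big),\qquad\|v(t)\|_X\le C_d\,\delta\,\varrho^{37/d^2}.$$

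*In particular, an open subset of $H^k(\mathbb R^d)$, which contains smooth compactly supported functions, leads to this blow-up.*

The threshold $d_0$ is not computed, so the conjecture remains open in low dimensions. We also do not exclude other stable regimes.

In Section 2 we write the equation in a space which does not depend on $d$. The limit problem is solved in Section 3 and the profile is constructed in Section 4. Its spectrum is determined in Section 5, and Section 6 completes the proof.

We end this section with the idea of the argument. In the variable $z=|x|^2/d$ the radial Laplacian tends to $2\partial_z$, and $n=|\psi|^2$ formally satisfies Liouville's equation $(\partial_t^2+4\partial_z^2)\log n=2n$. The limit problem has a whole curve of self-similar solutions, with a parameter $c$. For finite $d$ this curve persists if we allow one scalar defect $\mu(c)$ in the equation. The defect changes sign near $c=1$, which gives a true profile.

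Two limit modes are neutral without coming from a symmetry: the variation of $c$, and the quadrupole deformation. For finite $d$ their eigenvalues turn out to be approximately $-8/d$ and $-112/(3d^2)$. The remaining non-decaying modes come from symmetries, and Brouwer's theorem removes them.

Several tools are taken from earlier work. Expansions in $1/d$ are used in the physics of gravitational collapse, see [CP]. A scalar defect removed by the intermediate value theorem appears in [DS], [DL]. Fourier $L^1$ norms with a negative weight are used in [LL]. Lemma 2 is a collective compactness argument [An], and Section 6 follows the scheme of [Do].

## 2. The equation in frequency variables

Put $\psi=e^{i\theta}\varrho^{-2-i\omega}u(\tau,y)$, with $y=(x-x_0)/\varrho$ and $\tau=\log(\varrho(0)/\varrho)$. Then (1) becomes
$$u_\tau=i\Delta u-(2+i\omega+y\cdot\nabla)u+i\big((-\Delta)^{-1}|u|^2\big)u,\tag{3}$$
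whose stationary equation is (2). Throughout, $d\ge8$, $\varepsilon=1/d$ and $z=|y|^2/d$. A prime on a radial function means $\partial_z$. On radial functions, $\Delta=\Delta_0:=2\partial_z+4\varepsilon z\partial_z^2$.

Let $H$ be a real spherical harmonic of degree $j$. We say that
$$u(y)=i^{-j}\int_0^\infty\!\!\int_{S^{d-1}}e^{i\sqrt{2\sigma}\,\vartheta\cdot y}H(\vartheta)f(\sigma)\,d\vartheta\,d\sigma$$
lies in *sector $j$* and has *density* $f$. Here $d\vartheta$ is normalized, and $H=1$ if $j=0$. For $d=\infty$ and $j=0$ we put $u(z)=\int_0^\infty e^{-\sigma z}f\,d\sigma$. When $d$ is fixed, we often use one letter for a function and its density.

The operators $-\Delta$ and $-y\cdot\nabla$ act on densities as $2\sigma$ and $2D$, where $Df=\partial_\sigma(\sigma f)$. Conjugation acts as conjugation. By the Funk–Hecke formula, multiplication by a radial function with density $a$ acts as $f\mapsto a*f$, where
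$$\int(a*f)\,\phi=\iint a(\sigma')f(\sigma)\;\mathbb E\Big[\phi(S)\,P_j\Big(\frac{\sqrt\sigma+\sqrt{\sigma'}\,\Theta}{\sqrt S}\Big)\Big]d\sigma'd\sigma,\qquad S=\sigma+\sigma'+2\sqrt{\sigma\sigma'}\,\Theta .$$
Here $\Theta$ is a coordinate of a uniform point of $S^{d-1}$. The polynomial $P_j$ is the Gegenbauer polynomial with $P_j(1)=1$, so $|P_j|\le1$. For $d=\infty$ we take $\Theta=0$ and $P_j(t)=t^j$, and we also allow $j=\infty$, with $P_\infty=0$.

Write $\|f\|_a=\int\sigma^a|f|\,d\sigma$ and $w=\sigma^{-3/4}+\sigma^2$. Let
$$E=L^1(w\,d\sigma),\qquad E_0=L^1((1+\sigma^2)\,d\sigma).$$
The function $|\xi|^{-2a}$ is superharmonic for $0\le a\le3$. This and the triangle inequality give
$$\mathbb E\,S^{-a}\le\max(\sigma,\sigma')^{-a}\quad(0\le a\le3),\qquad S^k\le1.1\,\sigma^k+C_k\sigma'^k\quad(k\ge0).\tag{4}$$
Put $V[f,g]=(2\sigma)^{-1}\operatorname{Re}(\bar f*g)$ and $V[f]=V[f,f]$. By (4), uniformly in $d$ and $j$,
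$$\|a*f\|_E\lesssim\|a\|_{E_0}\|f\|_E,\qquad\|V[f,g]\|_{-1/2}+\|V[f,g]\|_3\lesssim\|f\|_E\|g\|_E.\tag{5}$$
More generally, $V[f,g]$ has one more positive moment than $f$ and $g$.

Equation (2) now reads
$$F_d(q,\omega):=(A-i\omega)q+iV[q]*q=0,\qquad A=2\sigma\partial_\sigma-2i\sigma .$$
The operator $A$ does not depend on $d$. It generates the semigroup
$$e^{\tau A}f(\sigma)=e^{-i(e^{2\tau}-1)\sigma}f(e^{2\tau}\sigma),\qquad\|e^{\tau A}f\|_a=e^{-(2+2a)\tau}\|f\|_a.\tag{6}$$
In sector $j$, the linearization at a radial $(q,\omega)$ is
$$Lf=(A-i\omega)f+iV[q]*f+2i\,q*V[q,f].$$
It is real-linear. Its spectrum is that of the complexification, which acts on pairs $(f_+,f_-)$ standing for $(f,\bar f)$.

**Lemma 1.** *Let $d_n\to\infty$, $j_n\to j\le\infty$, $\sigma_n\to\sigma>0$ and $a\in E_0$. Then $a*\delta_{\sigma_n}$, computed for $(d_n,j_n)$, converges to $a*\delta_\sigma$, computed for $(\infty,j)$, in $L^1$ with weight $S^{-1}+S^2$. Consequently, for fixed $f,g\in E$, the product $a*f$ converges in $E$ and $V[f,g]$ converges in $E_0$.*

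*Proof.* By (4) we may assume $a\in C_c^\infty(0,\infty)$. For $\eta>0$, the event $|\Theta|>\eta$ has probability $o(1)$. By (4) and Cauchy–Schwarz it contributes $o(1)$.

On the complement, with $\eta$ small, $\sigma'\mapsto S$ is $C^1$-close to translation by $\sigma$. The argument of $P_j$ is close to $\sqrt{\sigma/(\sigma+\sigma')}$, which stays in a compact subset of $(0,1)$. Laplace's formula gives $P_j(t)=\mathbb E(t+i\sqrt{1-t^2}\,\Theta')^j$, with $\Theta'$ a coordinate on $S^{d-2}$. Hence $P_j(t)-t^j\to0$ on such sets, uniformly in $j$.

The last assertion follows by dominated convergence. ◇

**Lemma 2.** *Let $d_n\to\infty$, $j_n\to j\le\infty$, $q_n\to q$ in $E$ and $\omega_n\to\omega$. Assume $\|V[q]\|_0<4.1$ for $d=\infty$. Let $L_n$ and $L$ be the corresponding operators.*

*(a) The spectrum of $L$ in $\operatorname{Re}\lambda\ge-1/4$ consists of finitely many eigenvalues of finite multiplicity. Fix small discs around them. For large $n$, the spectrum of $L_n$ in this half-plane lies in the discs. The Riesz projections of $L_n$ for each disc converge strongly to that of $L$, and eventually have the same rank.*

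*(b) Suppose $K_n'\to K'$ in norm, $K'$ is compact and $L+K'$ is invertible. Then $L_n+K_n'$ is invertible for large $n$, and the inverses converge strongly.*

*Proof.* Write $L_n=G_n+K_n$, where
$$G_nf=(A-i\omega_n)f+iV[q_n]*(1_{\sigma>R}f).$$
By (4), for a large $R$ independent of $n$, the last term has $E$-norm at most $5\|f\|_2$. By (6), the right derivative of $\|f\|_E$ along the flow of $G_n$ is at most $-\frac12\|f\|_{-3/4}-6\|f\|_2+5\|f\|_2$. Thus $\|e^{\tau G_n}\|\le e^{-\tau/2}$.

These semigroups converge strongly, by Lemma 1 and the Dyson series. So $R_n(\lambda)=(\lambda-G_n)^{-1}$ converges strongly to $R(\lambda)$, uniformly in $\operatorname{Re}\lambda\ge-1/3$.

Next we show that $K_n\to K$ in norm, with $K$ compact. An operator $f\mapsto\int k(\sigma)f(\sigma)\,d\sigma$ on $E$ has norm $\sup\|k\|/w$. It is compact if $k/w$ has relatively compact range. By (5) we may replace $q_n$ and $V[q_n]$ by their limits $q$ and $V$. The relevant kernels are
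$$1_{\sigma\le R}\,V*\delta_\sigma\in E,\qquad S^{-1}(\bar q*\delta_\sigma)\in E_0.$$
By (4), their norms are $o(w(\sigma))$ as $\sigma\to0$ and $\sigma\to\infty$, uniformly in $n$. By Lemma 1 they converge uniformly on compact intervals. The second operator is followed by $W\mapsto q*W$, which converges strongly. This proves the claim.

It follows that $R_nK_n\to RK$ in norm, uniformly in $\operatorname{Re}\lambda\ge-1/3$. Also $\|RK\|\to0$ as $|\lambda|\to\infty$ there, by the Riemann–Lebesgue lemma. We have
$$\lambda-L_n=(\lambda-G_n)(1-R_nK_n).$$
The analytic Fredholm theorem now gives (a), except for the ranks. Replacing $K_n$ by $K_n+K'_n$ gives (b).

The Riesz projection of a disc is $\Pi_n=\frac1{2\pi i}\oint(1-R_nK_n)^{-1}R_nK_nR_n\,d\lambda$. So $\Pi_nx_n$ has a convergent subsequence whenever $x_n$ is bounded. Strong convergence gives $\operatorname{rank}\Pi_n\ge\operatorname{rank}\Pi$ for large $n$. If the inequality were strict infinitely often, there would be unit vectors $x_n=\Pi_nx_n$ in $\ker\Pi$. A limit point $x$ would satisfy $x=\Pi x=0$, which is absurd. ◇

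**Lemma 3.** *Let $\operatorname{Re}\lambda>-1/2$ and $\|V\|_0\le4.1$. Let $f\in\operatorname{dom}A$ solve $(\lambda+i\omega-A)f=iV*f+g$ in any sector. Then $\|f\|_k\le C_k(\|g\|_k+\|V\|_k\|f\|_0)$ for $k>2$.*

*Proof.* Let $m=\sigma^2\min(\sigma,\rho)^{k-2}$. The flow (6) multiplies the $L^1(m)$ norm by at most $e^{-6\tau}$. As in (4), $m(S)\le1.1\,m(\sigma)+C_k\sigma'^k$. Hence
$$5.5\int m|f|\le4.51\int m|f|+C_k\|V\|_k\|f\|_0+\|g\|_k.$$
Now let $\rho\to\infty$. ◇

Finally we introduce classes of smooth densities. For $m=0,1,2$, let $\mathcal S_m$ be the space of densities with $\|D^nf\|_a<\infty$ for all $n\ge0$ and all $a>-1-m$. Its bounded sets are relatively compact. We use the following operations.

- Radial products map $\mathcal S_m\times\mathcal S_{m'}$ to $\mathcal S_{m+m'+1}$ if $m+m'\le1$. This follows from (4), since $D$ is a derivation for them.
- $\Delta_0$ and $\partial_z=-(1-2\varepsilon D)^{-1}\sigma$ map $\mathcal S_m$ to $\mathcal S_{m+1}$. The formula comes from $\Delta_0=(2-4\varepsilon D)\partial_z$. The operator $(-\Delta_0)^{-1}$ maps $\mathcal S_{m+1}$ to $\mathcal S_m$.
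- Multiplication by $y_1y_2$ sends radial functions to sector 2. Up to a constant depending on $d$, it acts on densities as
$$J=\sigma^{-1}(1-2\varepsilon\sigma\partial_\sigma)(1-2\varepsilon-2\varepsilon\sigma\partial_\sigma):\mathcal S_{m+1}\to\mathcal S_m.$$
To see this, apply $-\partial_{\xi_1}\partial_{\xi_2}$ to $\hat u=\mathrm{const}\cdot\sigma^{1-d/2}f$.
- A function of $z$ with density $f$ for $d=\infty$ has density $\Lambda_df$ in dimension $d$. Here $\Lambda_df$ is the image of $f\,d\sigma$ under multiplication by the random variable $\chi^2_d/d$. Indeed, $e^{-\sigma|y|^2/d}$ is a Gaussian characteristic function. The map $\Lambda_d$ preserves $\mathcal S_m$.

All these operations are bounded uniformly in $d$. As $d\to\infty$ they converge on each fixed element to their values at $\varepsilon=0$, with $\Lambda_\infty=1$. For products this follows from Lemma 1 and interpolation.

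## 3. The limit problem

In this section $d=\infty$. For $c>0$ put $s=z+c$ and $\gamma=1+c^2$. A direct substitution shows that
$$Q_c=2\sqrt\gamma\,s^{-1-ic},\qquad V_c=2\gamma/s,\qquad\omega=2c$$
solve the limit equations
$$2(i-z)Q'+(-2-i\omega+iV)Q=0,\qquad-2V'=|Q|^2.$$
The density of $Q_c$ is $q_c=2\sqrt\gamma\,\sigma^{ic}e^{-c\sigma}/\Gamma(1+ic)\in\mathcal S_0$. Also $\|V[q_c]\|_0=2\gamma/c$, which equals $4$ at $c=1$.

Let $L_c$ be the radial linearization and $\dot q_c=\partial_cq_c$. Phase invariance and differentiation in $c$ and in $z$ give
$$L_c(iq_c)=0,\qquad L_c\dot q_c=2iq_c,\qquad L_cQ_c'=2Q_c'.\tag{7}$$

Consider the complexified equation $(\lambda-L_c)x=g$. Laplace transforms of elements of $E$ are holomorphic in $\operatorname{Re}z>0$ and of class $C^2$ up to the boundary. Divide the components of $x$ and $g$ by $2\sqrt\gamma\,s^{-1\mp ic}$, and call the quotients $\varphi_\pm$ and $\alpha_\pm$. Put
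$$N(x)=\varphi_++\varphi_-,\qquad n=4\gamma/s^2,\qquad D_\pm=\lambda+2(z\mp i)\partial_z.$$
The equation becomes
$$D_\pm\varphi_\pm\mp iW=\alpha_\pm,\qquad-2W'=nN,\qquad W(+\infty)=0.\tag{8}$$
One checks that
$$(D_-+2)D_+=(D_++2)D_-=\mathcal P:=4(1+z^2)\partial_z^2+(4\lambda+8)z\partial_z+\lambda(\lambda+2).$$
Therefore
$$(\mathcal P-2n)N=\Sigma(g):=(D_-+2)\alpha_++(D_++2)\alpha_-.\tag{9}$$

For $\lambda=0$ and $\lambda=2$, the homogeneous equation has the solutions $N_0=(1-cz)/s$ and $N_2=1/s$. In fact $N(\dot q_c)=-2N_0/\gamma$ and $N(Q_c')=-2N_2$. For these two values of $\lambda$ define
$$\ell_\lambda(g)=\int_{-i}^{i}(1+z^2)^{\lambda/2}N_\lambda\,\Sigma(g)\,dz.$$
The operator $\mathcal P$ is symmetric for this weight, and the boundary terms vanish at $\pm i$. So $\ell_\lambda$ *vanishes on the range of* $\lambda-L_c$. All the integrals below reduce to
$$\int_{-i}^i\frac{dz}{s^2}=\frac{2i}\gamma,\qquad\int_{-i}^i\frac{dz}{s^3}=\frac{2ic}{\gamma^2},\qquad\int_{-i}^i\frac{dz}{s^4}=\frac{2i(3c^2-1)}{3\gamma^3}.$$

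**Lemma 4.** *The only eigenvalues of $L_c$ in $\operatorname{Re}\lambda>-1/2$ are $0$ and $2$. Their generalized eigenspaces are spanned by $\{iq_c,\dot q_c\}$ and by $Q_c'$, respectively. Moreover,*
$$\ell_0(iq_c)=0,\qquad\ell_0(\dot q_c)=8i/\gamma,\qquad\ell_2(Q_c')=-16i/\gamma.$$

*Proof.* Let $\mathcal E_\lambda$ be the space of those $x$ for which $(\lambda-L_c)x$ is a multiple of the phase mode $iq_c$. For such $x$, $\alpha_+=-\alpha_-$ is constant. Hence $\Sigma=0$, and $N(x)$ solves the homogeneous equation (9).

If $N(x)=0$, then $W=0$ and (8) gives $\varphi_+'=0$. So $x$ is itself a multiple of the phase mode.

With $\kappa=1-\lambda/2$, the homogeneous equation has the solutions
$$N^\pm=\kappa(z\mp i)^{\kappa-1}-(1\pm ic)\frac{(z\mp i)^\kappa}{s}.$$
Indeed, $D_+(z-i)^{\kappa-1}=0$ and
$$\mathcal P\,\frac{(z-i)^\kappa}{s}=\frac{8\gamma(z-i)^\kappa}{s^3}-\frac{8(1-ic)\kappa(z-i)^{\kappa-1}}{s^2}.$$
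The other sign is symmetric.

Suppose $\kappa\ne0,1$. Since $\operatorname{Re}\kappa<5/4$, the derivative of $N^\pm$ is unbounded at $\pm i$, while $N^\pm$ is smooth at $\mp i$. So no nonzero solution is $C^1$ at both points, and $\lambda$ is not an eigenvalue.

Now let $\lambda\in\{0,2\}$. The Wronskian of two solutions is a constant times $(1+z^2)^{-1-\lambda/2}$. Hence the $C^1$ solutions are the multiples of $N_\lambda$, and $\dim\mathcal E_\lambda\le2$.

For $x\in\mathcal E_\lambda$, adding the two equations in (8) gives $(\lambda+2z\partial_z)N=2i(\varphi_+-\varphi_-)'$. Therefore
$$\Sigma(x)=(2\lambda+2+4z\partial_z)N(x).$$
When $N(x)=N_\lambda$, integration by parts gives
$$\ell_0(x)=[2zN_0^2]_{-i}^i=-4i,\qquad\ell_2(x)=4\int_{-i}^i s^{-2}dz=8i/\gamma.$$
This proves the stated values. It also shows that an element of $\mathcal E_\lambda$ in the range of $\lambda-L_c$ has $N=0$. So $(\lambda-L_c)x\in\mathcal E_\lambda$ implies $x\in\mathcal E_\lambda$. The generalized eigenspace is thus contained in $\mathcal E_\lambda$, and (7) identifies it. ◇

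**Lemma 5.** *Let $c=1$ and $1\le j\le\infty$. In sector $j$, the limit operator has no eigenvalue in $\operatorname{Re}\lambda>-1/2$, except possibly $\lambda=1$ when $j=1$ and $\lambda=0$ when $j=2$. Each has algebraic multiplicity at most one. For $j=2$, $q_1$ is an eigenvector.*

*Proof.* For $j=\infty$ the operator is $A-2i$, and (6) applies.

For finite $j$, Lemma 3 and induction show that generalized eigenvectors have all positive moments. Multiplication by $\sigma^{j/2}$ intertwines the operator in sector $j$ with $L_1-j$. So Lemma 4 applies with $\lambda+j$ in place of $\lambda$. Finally, $\sigma q_1$ is the density of $-Q_1'$. ◇

## 4. Existence of the profile

Let $p=\Lambda_dq_c$ be the density of $Q_c(|y|^2/d)$. Since $\Delta_0=2\partial_z+4\varepsilon z\partial_z^2$, we have exactly
$$F_d(p,2c)=\varepsilon e,\qquad e=4izQ_c''+iQ_c\,(-\Delta_0)^{-1}(4zV_c'').$$
Both $zQ_c''$ and $zV_c''$ lie in $\mathcal S_1$. So $p$, $e$ and their $c$-derivatives are bounded in $\mathcal S_0$ and converge as $d\to\infty$, locally uniformly in $c$. The limit of $e$ is
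$$e_c=iQ_c\,\frac{4z(1+ic)(2+ic)+4\gamma(2z+c)}{s^2}.$$
For $\lambda=0$ we have $\Sigma=2\partial_z[(z+i)\alpha_++(z-i)\alpha_-]$. This gives
$$\Sigma(e_c)=\frac{16(4-5c^2)}{s^2}+\frac{96c(c^2-1)}{s^3}.$$
Since $\int_{-i}^iN_0s^{-2}dz=0$ and $\int_{-i}^iN_0s^{-3}dz=-2i/(3\gamma^2)$, we obtain
$$\frac{\ell_0(e_c)}{\ell_0(\dot q_c)}=\frac{8c(1-c^2)}{1+c^2}.\tag{10}$$

**Theorem 2.** *For all large $d$ there are $c_d\to1$ and a solution of $F_d(q,\omega)=0$ of the form*
$$q=\Lambda_dq_{c_d}+\varepsilon f,\qquad\omega=2c_d+O(\varepsilon),$$
*with $f$ bounded in $\mathcal S_0$ uniformly in $d$.*

*Proof.* Let $\Pi$ be the Riesz projection of $L_1$ at $0$. Write $x\in E$ as
$$x=f+\nu\,iq_1+\mu\,\dot q_1,\qquad\Pi f=0,\quad\nu,\mu\in\mathbb R.$$
For $c$ in a small compact interval $I$ around $1$, we first solve the equation with a defect,
$$F_d(p+\varepsilon f,\,2c+\varepsilon\nu)=\varepsilon\mu\,\dot q_c.\tag{11}$$
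After division by $\varepsilon$, it reads
$$\mathcal Bx+e+\varepsilon\mathcal R(x)=0,\qquad\mathcal Bx=L^pf-i\nu p-\mu\dot q_c.$$
Here $L^p$ is the linearization at $(p,2c)$. The map $\mathcal R$ is polynomial and, by (5), its coefficients and their $c$-derivatives are uniformly bounded.

At $(d,c)=(\infty,1)$ we have $\mathcal B=L_1(1-\Pi)-\Pi$, which is invertible. Choose $I$ so that $\mathcal B$ remains invertible at $d=\infty$ and $2\gamma/c<4.1$ on $I$.

The operator $\mathcal B-L^p$ has rank at most two and converges in norm. Apply Lemma 2(b) to sequences $(d_n,c_n)\to(\infty,c)$. It shows that $\mathcal B^{-1}$ is uniformly bounded for large $d$ and converges strongly, uniformly on $I$.

The contraction principle now gives a bounded solution $x_d(c)$, of class $C^1$ in $c$, with
$$x_d=-\mathcal B^{-1}e+O(\varepsilon),\qquad\partial_cx_d=-\mathcal B^{-1}(\partial_c\mathcal B\,x_d+\partial_ce)+O(\varepsilon).$$
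The bounded operators $\partial_c\mathcal B$ converge strongly. So $x_d$ converges in $C^1(I;E)$ to the solution of
$$L_cf-i\nu q_c+e_c=\mu\dot q_c.$$
Applying $\ell_0$ and using (10), we get
$$\mu_d(c)\longrightarrow\frac{8c(1-c^2)}{1+c^2}\quad\text{in }C^1(I).\tag{12}$$
Thus $\mu_d$ has a zero $c_d\to1$, and $\mu_d'(c_d)\to-8$. At this zero, (11) is the profile equation.

It remains to bound $f$ in $\mathcal S_0$. It solves
$$(i\omega-A)f=iV[q]*f+e-i\nu p+iV[f,q+p]*p.$$
Since $V$ gains one moment, Lemma 3 and induction bound all positive moments of $f$.

By (4) and (5), the two products on the right are bounded in $\|\cdot\|_{-a}$ for $0\le a\le5/4$. Hence (6) bounds $\|f\|_{-a}$ for every $a<1$.

Finally, $A=2D-2-2i\sigma$. Applying $D^{n-1}$ to the equation expresses $D^nf$ through derivatives of lower order, and induction concludes. ◇

From now on $Q$ is the function with density $q$, and $V=(-\Delta)^{-1}|Q|^2$. We put
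$$Y=(2+i\omega+y\cdot\nabla)Q=i(\Delta Q+VQ).$$
The second expression shows that $Y$ is bounded in $\mathcal S_1$.

*Proof of Theorem 1(i).* The densities of $Q$ and $V$ lie in $\mathcal S_0$. So their Fourier transforms decrease rapidly and are $O(|\xi|^{2-d-\eta})$ at the origin, for every $\eta>0$. Hence $Q$ is smooth and belongs to $X$. The convergence as $d\to\infty$ follows from Theorem 2.

For large $d$, the probability density of $\sqrt d\,\Theta$ is bounded in $W^{3,1}(\mathbb R)$. Therefore $|\mathbb E\,e^{i\sqrt{2\sigma}|y|\Theta}|\lesssim(\sigma z)^{-3/2}$, and so $|Y|\lesssim z^{-3/2}$ uniformly in $d$.

Now $(z^{1+i\omega/2}Q)'=\frac12z^{i\omega/2}Y$. So $z^{1+i\omega/2}Q$ has a limit at infinity, and $|zQ|\ge2$ for $z\ge z_0$, with $z_0$ independent of large $d$. Increasing $z_0$ if necessary,
$$z(|Q|^2)'=\operatorname{Re}(\bar QY)-2|Q|^2<0\qquad(z\ge z_0).$$
On $[0,z_0]$, $(|Q|^2)'$ converges uniformly to $-16(1+z)^{-3}$. ◇

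## 5. The spectrum of the profile

Let $L$ be the linearization of (3) at $Q$. It acts on the space $\mathcal W$ of all functions, radial or not, with $\hat u\in L^1(w(|\xi|^2/2)\,d\xi)$. The invariances under phase, translation and scaling give
$$L(iQ)=0,\qquad L\,\partial_{y_k}Q=\partial_{y_k}Q,\qquad LY=2Y.\tag{13}$$

**Theorem 3.** *For large $d$, the spectrum of $L$ in $\operatorname{Re}\lambda\ge-1/4$ consists of $2$, $1$, $0$ and two real eigenvalues*
$$\lambda_{\rm rad}=-\frac{8+o(1)}{d},\qquad\lambda_{\rm quad}=-\frac{112/3+o(1)}{d^2}.$$
*The spectral projection $P$ for $\{0,1,2\}$ has as its range the span of the functions in (13), and*
$$\|e^{\tau L}(1-P)\|_{\mathcal W\to\mathcal W}\le C_d\,e^{-37\tau/d^2}.$$

*Proof.* Fix $d$ and split $L=G+K$ on $\mathcal W$ as in Lemma 2. Since $Q$ and $V$ are radial, the estimates made there hold unchanged. Thus $\|e^{\tau G}\|\le e^{-\tau/2}$. The kernels of $K$ are now built from the translates $\hat V(\cdot-\xi)$ and $\hat Q(\cdot-\xi)$. They depend continuously on $\xi\ne0$, so $K$ is compact.

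A compact perturbation of the generator does not change the essential growth bound. Beyond that bound, the spectrum consists of eigenvalues of finite multiplicity, and these determine the growth of the semigroup [EN, Section IV.2 and Theorem V.3.1]. So it suffices to locate the eigenvalues.

Their generalized eigenspaces are finite-dimensional and rotation invariant, so they split into sectors. Every sequence $j_n$ has a subsequence converging in $\mathbb N\cup\{\infty\}$. Hence Lemmas 2, 4 and 5 give the following description in $\operatorname{Re}\lambda\ge-1/4$, for large $d$ and all $j$ at once.

- For $j\ge3$ there is no eigenvalue.
- For $j=1$ there is at most one, and it is simple. By (13) it is $1$.
- For $j=0$ there is a simple eigenvalue near $2$, which is $2$ by (13). There is also a two-dimensional spectral subspace for eigenvalues near $0$, which contains $iQ$.
- For $j=2$ there is one simple eigenvalue $\lambda_{\rm quad}$, near $0$. It is real because the operator is real.

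Consider the two-dimensional subspace, with projection $\Pi_d$. Modulo $iq$, the operator $L$ acts on it as a real number $\lambda_{\rm rad}$. Differentiating (11) at $c_d$ gives
$$L\,\partial_cq=\varepsilon\mu_d'(c_d)\,\dot q_{c_d}\pmod{iq}.$$
Both $\Pi_d\partial_cq$ and $\Pi_d\dot q_{c_d}$ tend to $\dot q_1$, which is independent of $iq_1$. By (12), $\lambda_{\rm rad}=\varepsilon(-8+o(1))$.

The value of $\lambda_{\rm quad}$ is given by the next lemma. ◇

**Lemma 6.** $d^2\lambda_{\rm quad}\to-112/3$.

*Proof.* We build an approximate quadrupole mode from the exact modes of sectors 0 and 1. Put
$$\mathcal L=i\Delta_0-(4+i\omega+2z\partial_z)+iV,\qquad\tilde Y=-\frac{Y}{2c_d},\qquad\tilde W=(-\Delta_0)^{-1}2\operatorname{Re}(\bar Q\tilde Y).$$
The identity $LY=2Y$ and the $z$-derivative of (2) read
$$\mathcal L\tilde Y+iQ\tilde W=0,$$
$$\mathcal LQ'+iQV'=-4i\varepsilon Q'',\qquad-\Delta_0V'=2\operatorname{Re}(\bar QQ')+4\varepsilon V''.$$
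Define $\zeta=(Q'-\tilde Y)/\varepsilon$ and $\eta=(V'-\tilde W)/\varepsilon$. Then
$$\mathcal L\zeta+iQ\eta=-4iQ'',\qquad-\Delta_0\eta=2\operatorname{Re}(\bar Q\zeta)+4V''.\tag{14}$$

We claim that $\zeta$ and $\eta$ are bounded in $\mathcal S_1$. We have
$$\varepsilon\zeta=Q'+\frac{i}{2c_d}(\Delta_0Q+VQ),\qquad Q_c'+\frac i{2c}(2Q_c'+V_cQ_c)=0.$$
By Theorem 2, $Q-Q_{c_d}$ and $V-V_{c_d}$ are $O(\varepsilon)$ in $\mathcal S_0$. This gives the claim for $\zeta$. The claim for $\eta$ follows from (14).

Put $h=Q'+\varepsilon\zeta$ and $W=V'+\varepsilon\eta$. The terms of order $\varepsilon$ cancel in the identities
$$(\mathcal L+8i\varepsilon\partial_z)h+iQW=8i\varepsilon^2\zeta',$$
$$-(\Delta_0+8\varepsilon\partial_z)W=2\operatorname{Re}(\bar Qh)-8\varepsilon^2\eta'.$$
Since $\Delta(y_1y_2h)=y_1y_2(\Delta_0+8\varepsilon\partial_z)h$, we obtain exactly
$$L(y_1y_2h)=8i\varepsilon^2\big[y_1y_2\zeta'+Q\,(-\Delta)^{-1}(y_1y_2\eta')\big].\tag{15}$$

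Take any sequence $d\to\infty$ along which $\zeta$ and $\eta$ converge in $\mathcal S_1$. The limits solve (14) with $\varepsilon=0$ and $c=1$. In that case $s=z+1$, $V_1=4/s$ and $Q_1''=(1+3i)Q_1/s^2$.

Substitution shows that $\zeta=6iQ_1/s$, $\eta=8/s^2$ is a solution. By Lemma 4, the general solution is
$$\zeta=6iQ_1/s+bQ_1',\qquad\eta=8/s^2+bV_1',\qquad b\in\mathbb R.$$

In terms of densities, (15) says that $L(Jh)=\varepsilon^2r_d$. Here $Jh\to\sigma^{-1}Q_1'$ and $r_d\to\sigma^{-1}r$ in $E$, where
$$r=8i\zeta'-4iQ_1\eta=\big[96+16i+b(-24+24i)\big]\,Q_1/s^2.$$

Apply the rank-one Riesz projection of sector 2, which converges strongly by Lemma 2. We find that $d^2\lambda_{\rm quad}$ tends to the number $k$ for which $\sigma^{-1}(r-kQ_1')$ is in the range of the limit operator. By Lemma 3, a preimage has all positive moments. Multiplying it by $\sigma$, we see that $r-kQ_1'$ is in the range of $L_1-2$. Hence $k=\ell_2(r)/\ell_2(Q_1')$.

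For $a\in\mathbb C$ and $\lambda=2$ we have $\Sigma(aQ_1/s^2)=8(\operatorname{Re}a+\operatorname{Im}a)/s^3$. Also $\int_{-i}^i(1+z^2)s^{-4}dz=i/3$, and $\ell_2(Q_1')=-8i$ by Lemma 4. Therefore
$$\frac{\ell_2(aQ_1/s^2)}{\ell_2(Q_1')}=-\frac{\operatorname{Re}a+\operatorname{Im}a}{3}.$$
The term with $b$ contributes nothing, and $k=-112/3$. This value does not depend on the sequence chosen. ◇

## 6. Proof of Theorem 1(ii)

Fix a large $d$ and put $\beta=37/d^2$. Constants may now depend on $d$.

*Estimates in $X$.* The exponent $p$ satisfies $d/p'=7/4$. So $|\xi|^{-3/2}\in L^{p'}_{\rm loc}$, and $X\subset\mathcal W$.

For $f,g\in X$, Young's inequality puts the Fourier transform of $f\bar g$ in $L^r$, with $d/r'=7/2$. Since $|\xi|^{-2}\in L^{r'}_{\rm loc}$, the transform of $(-\Delta)^{-1}(f\bar g)$ lies in $L^1((1+|\xi|^4)d\xi)$. Thus the nonlinearity of (1) is a bounded trilinear map on $X$, and (1) is locally well posed in $X$.

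The flow of the linear part of (3) multiplies $\|\hat u\|_{L^p}$ by $e^{(d/p'-2)\tau}=e^{-\tau/4}$. Since $\hat Q,\hat V\in L^p$, the potential terms of $L$ map $\mathcal W$ boundedly to functions with Fourier transform in $L^p$. Duhamel's formula and Theorem 3 then give
$$\|e^{\tau L}(1-P)v\|_X\le Ce^{-\beta\tau}\|v\|_X.$$
The range of $P$ lies in $X$, and $e^{\tau L}P$ is bounded for $\tau\le0$.

*Decaying solutions.* With $u=Q+v$, equation (3) reads $v_\tau=Lv+\mathcal N(v)$. Here $\mathcal N$ is a sum of bounded quadratic and cubic terms. For small $v_0\in X$, the contraction principle in the norm $\sup e^{\beta\tau}\|v(\tau)\|_X$ solves
$$v(\tau)=e^{\tau L}(1-P)v_0+\int_0^\tau e^{(\tau-\tau')L}(1-P)\mathcal N(v)\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')L}P\mathcal N(v)\,d\tau'.$$
The solution depends continuously on $v_0$ and satisfies $\|v(\tau)\|_X\le Ce^{-\beta\tau}\|v_0\|_X$. It solves (3), and its initial value is $v_0$ exactly when
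$$Pv_0=-\int_0^\infty e^{-\tau'L}P\mathcal N(v)\,d\tau'.\tag{16}$$
The right side is $O(\|v_0\|_X^2)$.

*Choice of the parameters.* Put $a=\sqrt{2T}$ and $\pi=(a-1,\theta,x_0)\in\mathbb R^{d+2}$. The datum $\psi_0$ corresponds to
$$v_0=e^{-i\theta}a^{2+i\omega}\psi_0(a\,\cdot+x_0)-Q=(a-1)Y-\theta\,iQ+x_0\cdot\nabla Q+o(|\pi|)+O(\delta).$$
This depends continuously on $\pi$. The linear terms define an isomorphism from $\mathbb R^{d+2}$ onto the range of $P$.

So (16) takes the form $\pi=\Phi(\pi)$, with $\Phi$ continuous and $|\Phi(\pi)|\le o(|\pi|)+C\delta$. For small $\delta$, $\Phi$ maps the ball $|\pi|\le2C\delta$ into itself. Brouwer's theorem gives a fixed point. For these parameters $\|v_0\|_X\le C\delta$. Since $e^{-\tau}=\varrho/a$, the estimate in (ii) follows.

*Finite energy data.* If $\psi_0\in H^k$ with $k>d/2+4$, Young's inequality gives
$$\big\|\big((-\Delta)^{-1}|\psi|^2\big)\psi\big\|_{H^k}\le C\|\psi\|_X^2\|\psi\|_{H^k}.$$
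So the solution remains in $H^k$ on $[0,T)$. It blows up at $T$, with $2(T-t)\|\psi(t)\|_{L^\infty}\to|Q(0)|$.

Finally, $H^k$ embeds continuously in $X$, and $C_c^\infty$ is dense in $X$. Hence a small ball of $X$ around $Q$ meets $H^k$ in an open set containing compactly supported smooth functions. ◇
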